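\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\KK{{\mathbb K}}
\def\Kb{{\overline{\mathbb K}}}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\n{\mathfrak n}
\def\fa{\mathfrak a}
\def\m{\mathfrak m}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\Lo}{\otimes^{\mathbf L}}

\begin{document}

\title[The isomorphism problem for solvable Lie algebras]
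{Frobenius powers and the isomorphism problem \\ for enveloping algebras of solvable Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The isomorphism problem asks whether a finite dimensional Lie algebra $\g$ over a field of characteristic $0$ is determined by the associative algebra $U(\g)$. Campos, Petersen, Robert-Nicoud and Wierstra solved it for nilpotent Lie algebras. We solve it for all solvable Lie algebras, and prove that a solvable $\g$ is even determined by the derived category of $U(\g)$. The central step is a linearity theorem for graded isomorphisms. It is obtained by reducing modulo $p$ and constraining an element through its central $p$-th power, in a way that resembles an argument of Wu and Yakimov for root of unity quantum cluster algebras. We also show that the result fails in dimension $5$ in every positive characteristic.
\end{abstract}
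\maketitle

\section{Introduction}

\subsection{The isomorphism problem for enveloping algebras}\label{1.1}
Let $\KK$ be a field, of characteristic $0$ unless stated otherwise. All Lie algebras will be finite dimensional, and all isomorphisms and equivalences will be $\KK$-linear.

A Lie algebra $\g$ is the space of primitive elements of the Hopf algebra $U(\g)$. An old question, recorded by Bergman \cite{B}, is whether $\g$ can be recovered without the coproduct. It has three versions of increasing strength. Is $\g$ determined by
\begin{enumerate}
\item the associative algebra $U(\g)$,
\item the category of $U(\g)$-modules,
\item the bounded derived category $D^b(U(\g))$ of $U(\g)$-modules?
\end{enumerate}

The first version was studied in dimension $3$ by Malcolmson \cite{M} and Chun--Kajiwara--Lee \cite{CKL}. Riley and Usefi \cite{RU} found many invariants of $\g$ that are determined by $U(\g)$, and Schneider and Usefi \cite{SU} treated nilpotent Lie algebras of dimension at most $6$. The main advance is due to Campos, Petersen, Robert-Nicoud and Wierstra \cite{CPRW}, who gave a positive answer for all nilpotent Lie algebras. For solvable Lie algebras, Vilca Rodr\'iguez, Schneider and Usefi \cite{VSU} settled dimension $4$ and the metabelian algebras whose derived subalgebra has codimension $1$. Tikaradze \cite{T} answered the third version for a class of Frobenius Lie algebras, using centers in positive characteristic. To our knowledge, the general solvable case has been open in all three versions.

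The method of \cite{CPRW} passes through the completion of $U(\g)$ at the augmentation ideal, which only sees the largest nilpotent quotient of $\g$. For example, it does not distinguish between the Lie algebras with basis $y,v_1,v_2$ and nonzero brackets $[y,v_1]=v_1$, $[y,v_2]=a v_2$ for different $a\in\KK^\times$.

\subsection{Main results}
Our first theorem answers all three questions for solvable Lie algebras. The field is not required to be algebraically closed, and the Lie algebras are not required to be algebraic.

\begin{thmintro}\label{A}
Let $\g$ and $\h$ be Lie algebras over a field of characteristic $0$, with $\g$ solvable. The following are equivalent:
\begin{enumerate}
\item[(i)] $\g\cong\h$;
\item[(ii)] $U(\g)\cong U(\h)$ as associative algebras;
\item[(iii)] $U(\g)$ and $U(\h)$ are Morita equivalent;
\item[(iv)] $D^b(U(\g))$ and $D^b(U(\h))$ are equivalent triangulated categories.
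\end{enumerate}
\end{thmintro}

An isomorphism $U(\h)\to U(\g)$ need not send $\h$ to $\g$. The second theorem shows that its leading term nevertheless comes from an isomorphism of Lie algebras. Let $I_\g$ be the ideal of $U(\g)$ generated by the nilradical of $\g$. Any isomorphism can be made to preserve the augmentations by composing it with a winding automorphism.

\begin{thmintro}\label{B}
Let $\g$ and $\h$ be solvable Lie algebras over a field of characteristic $0$, and let $\phi:U(\h)\to U(\g)$ be an algebra isomorphism preserving the augmentations. Then $\phi(I_\h)=I_\g$, and there is a Lie algebra isomorphism $\theta:\h\to\g$ such that
\[
\big(\phi-U(\theta)\big)(I_\h^k)\subseteq I_\g^{k+1},\quad\forall k\geq0.
\]
\end{thmintro}

Counterexamples to the isomorphism problem are known in positive characteristic \cite{RU,SU}. The third theorem shows that for solvable Lie algebras they persist when the characteristic is large compared with the dimension.

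\begin{thmintro}\label{C}
Over every field of positive characteristic there are nonisomorphic metabelian Lie algebras of dimension $5$ with isomorphic enveloping algebras.
\end{thmintro}

We do not solve the isomorphism problem for nonsolvable Lie algebras. For those we only recover the largest solvable quotient (Corollary \ref{quot}), and Theorem \ref{B} fails (Example \ref{takiff}).

\subsection{The method and related work}
Wu and Yakimov \cite{WY} proved that an endomorphism of a root of unity quantum cluster algebra which fixes the Frobenius center can only rescale the cluster variables. Their key observation is that the extreme terms of an element survive in its $\ell$-th power. Information about a central $\ell$-th power therefore determines the shape of the element itself \cite[Proposition 4.3]{WY}. They also describe the automorphisms fixing the full center as conjugations by normal monomials \cite[Theorem C]{WY}.

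In Sect. \ref{frob} we make a similar observation for enveloping algebras, with reduction modulo $p$ in place of specialization to a root of unity. The image $u$ of a generator of the nilradical has a central $p$-th power. Conjugations by normal elements restrict the extreme terms of $u^p$, and this forces $u$ to be linear. We also use that $u^p$ is annihilated by certain derivations, a device borrowed from the work of Belov-Kanel and Kontsevich on Weyl algebras \cite{BK}.

In Sect. \ref{deform} we pass from graded to filtered Lie algebras. The idea there is that of \cite{CPRW}: the Poincar\'e--Birkhoff--Witt (PBW) theorem splits Lie deformations off from associative ones. We give a direct proof of the version that we need, which has no nilpotency assumption. In Sect. \ref{der} we show that a derived equivalence identifies the quotients $U(\g)/I_\g^k$. This rests on the rigidity of tilting complexes under connected groups of automorphisms, a principle familiar from \cite{HS}.

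\subsection{Notation}
We write $\Kb$ for an algebraic closure of $\KK$. A character $\chi\in(\g/[\g,\g])^*$ defines a one dimensional module $\KK_\chi$, a winding automorphism $\tau_\chi$ of $U(\g)$, and a derivation $\partial_\chi$ of $U(\g)$:
\[
\tau_\chi(x)=x+\chi(x),\qquad \partial_\chi(x)=\chi(x),\qquad x\in\g.
\]
We refer to \cite{D} for standard facts on Lie algebras and enveloping algebras.

\section{Preliminaries on solvable Lie algebras}

\subsection{The nilradical filtration}\label{2.1}
Let $\g$ be solvable and let $\n$ be its nilradical, that is, its largest nilpotent ideal. It contains $[\g,\g]$, and its formation commutes with field extensions. Set
\[
\g^0:=\g,\qquad \g^1:=\n,\qquad \g^{i+1}:=[\n,\g^i]\quad(i\geq1).
\]
Then $[\g^i,\g^j]\subseteq\g^{i+j}$, so $\gr\g:=\bigoplus_i\g^i/\g^{i+1}$ is a graded Lie algebra.

\begin{definition}
A graded Lie algebra $L=L_0\oplus\dots\oplus L_c$ is \emph{admissible} if $L_0$ is abelian, $L_1$ generates $L_{>0}$, and the weights of $L_0$ on $L_1\otimes\Kb$ span $L_0^*\otimes\Kb$.
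\end{definition}

The \emph{roots} of $\g$ are the characters of the composition factors of the adjoint module over $\Kb$. Their common kernel is $\n\otimes\Kb$. For $i\geq1$ the module $\g^i/\g^{i+1}$ is a quotient of $(\g^1/\g^2)^{\otimes i}$, so every nonzero root is a sum of weights of $\g^1/\g^2$. Therefore $\gr\g$ is admissible.

For a graded Lie algebra $L=L_0\oplus\dots\oplus L_c$, grade $L[t]$ by $\deg t=-1$. A \emph{graded deformation} of $L$ is a $\KK[t]$-bilinear Lie bracket $\mu$ on $L[t]$, homogeneous of degree $0$, which reduces to the bracket of $L$ modulo $t$. Thus
\begin{equation}\label{mu}
\mu=\mu_0+t\mu_1+\dots+t^c\mu_c,\qquad \mu_k(L_i,L_j)\subseteq L_{i+j+k}.
\end{equation}
Its enveloping algebra over $\KK[t]$ will be denoted by $U(\mu)$.

Identify $\g$ with $L:=\gr\g$ as a vector space by splitting the filtration. The homogeneous components of the bracket of $\g$ then define a graded deformation $\mu$ of $L$, which specializes to $\g$ at $t=1$. Write $I:=I_\g$, and set $I^k:=U(\g)$ for $k\leq0$.

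\begin{lemma}\label{rees}
We have $\bigcap_k I^k=0$. The assignment $x\mapsto xt^{-i}$ for $x\in L_i$ defines an isomorphism of graded $\KK[t]$-algebras $U(\mu)\cong\bigoplus_{k\in\mathbb Z}I^kt^{-k}$. In particular,
\[
U(\mu)/(t^m)\cong\bigoplus_{k\in\mathbb Z}I^k/I^{k+m}
\quad\text{and}\quad U(\gr\g)\cong\gr_IU(\g).
\]
\end{lemma}

\begin{proof}
Choose a homogeneous basis of $L$, and let $F^k\subseteq U(\g)$ be the span of the ordered monomials of total degree at least $k$. Reordering a product does not lower this degree, so $F^jF^k\subseteq F^{j+k}$. Since $F^1=I$, we get $I^k\subseteq F^k$. The opposite inclusion follows from $\g^i\subseteq I^i$. Both statements now follow from the PBW theorem.
\end{proof}

\subsection{A module theoretic description of $I_\g$}
Call two finite dimensional simple modules \emph{linked} if they are related by the equivalence relation generated by the nonvanishing of $\Ext^1$.

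\begin{lemma}\label{link}
If $\KK=\Kb$ and $\g$ is solvable, then $I_\g$ is the intersection of the annihilators of the finite dimensional simple modules linked to $\KK_0$.
\end{lemma}

\begin{proof}
By Lie's theorem the finite dimensional simple modules are the $\KK_\lambda$, and $\Ext^1(\KK_\lambda,\KK_{\lambda+\chi})=H^1(\g,\KK_\chi)$. Let $\chi\neq0$. The cocycles are the $f\in\g^*$ with
\[
f([x,y])=\chi(x)f(y)-\chi(y)f(x),
\]
and the coboundaries are the multiples of $\chi$. A cocycle which is not a coboundary restricts to a nonzero homomorphism of $\g$-modules $\Ker\chi\to\KK_\chi$. So $H^1(\g,\KK_\chi)\neq0$ implies that $\chi$ is a root.

Conversely, let $\chi\neq0$ be a weight of $\g^1/\g^2$. As $\fa:=\g/\n$ is abelian, $\KK_\chi$ is a quotient of $\g^1/\g^2$. Hence $\g$ has a quotient which is an extension of $\fa$ by $\KK_\chi$. In this quotient, the centralizer of an element $x$ with $\chi(x)=1$ is a subalgebra complementary to $\KK_\chi$. The projection onto $\KK_\chi$ along it is a cocycle which does not vanish on $\n$, so it is not a coboundary.

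Thus the characters linked to $0$ form the subgroup of $\fa^*$ generated by the roots. It contains a basis of $\fa^*$, so it is Zariski dense because the characteristic is $0$. The lemma follows from $U(\g)/I_\g=S(\fa)$.
\end{proof}

\section{Frobenius powers and graded isomorphisms}\label{frob}

\subsection{Roots of central elements}\label{3.1}
In this subsection the characteristic of $\KK$ is arbitrary. Consider a semidirect product $\fa\ltimes V$ of two abelian Lie algebras. Assume that there are a basis $y_1,\dots,y_r$ of $\fa$ and nonzero vectors $v_1,\dots,v_r\in V$ such that
\begin{equation}\label{eigen}
[y_i,v_j]=\delta_{ij}v_j.
\end{equation}
The action of $\fa$ on $V$ need not be semisimple. Set $B:=U(\fa\ltimes V)$.

Let $B_i$ be the subalgebra generated by $V$ and the $y_j$ with $j\neq i$. Each $b\in B$ is uniquely written as $\sum_ky_i^kb_k$ with $b_k\in B_i$. For $b\neq0$, let $\deg_ib$ be the largest $k$ with $b_k\neq0$. Since $B$ is an Ore extension of the domain $B_i$, extreme terms do not cancel in products, and so
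\begin{equation}\label{deg}
\deg_i(b^n)=n\deg_ib.
\end{equation}

Let $\tau_i$ and $\partial_i$ be the winding automorphism and the derivation attached to the character $y_j\mapsto\delta_{ij}$, $V\mapsto0$. By \eqref{eigen},
\[
bv_i=v_i\tau_i(b),\quad\forall b\in B.
\]
Thus $v_i$ is a normal element and $\tau_i$ fixes the center of $B$. In the terminology used in \cite{WY}, $\tau_i$ belongs to the ozone group of $B$. The next proposition is our counterpart of \cite[Proposition 4.3]{WY}.

\begin{proposition}\label{root}
Let $\KK$ have characteristic $p>0$. Let $u\in B$ be a nonzero element such that $(\ad u)^{p-1}$ annihilates $\fa\ltimes V$ and $\partial_1u,\dots,\partial_ru$. Then $p$ divides $\deg_iu$ for all $i$.
\end{proposition}

\begin{proof}
The element $z:=u^p$ is central, because $\ad z=(\ad u)^p$ annihilates the generators of $B$. Hence $\tau_i(z)=z$. Moreover,
\[
\partial_iz=\sum_{j=0}^{p-1}u^j(\partial_iu)u^{p-1-j}=(\ad u)^{p-1}(\partial_iu)=0,
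\]
so all exponents of $y_i$ in $z$ are divisible by $p$. Put $d:=\deg_iu$ and assume that $d>0$. By \eqref{deg},
\[
z=\sum_{k=0}^dy_i^{pk}z_k,\qquad z_k\in B_i,\quad z_d\neq0.
\]
Since $\tau_i(y_i^p)=y_i^p+1$, the coefficient of $y_i^{p(d-1)}$ in $\tau_i(z)-z$ is $dz_d$. Therefore $p\mid d$.
\end{proof}

\begin{corollary}\label{lnd}
If $\KK$ has characteristic $0$ and $u\in B$ is such that $\ad u$ is locally nilpotent, then $u\in S(V)$.
\end{corollary}

\begin{proof}
Assume that $u\neq0$, and extend $v_1,\dots,v_r$ to a basis of $V$. Choose $N\geq1$ such that $\deg_iu\leq N$ for all $i$, and $(\ad u)^N$ annihilates $\fa\ltimes V$ and all $\partial_iu$. Let $\Lambda\subset\KK$ be the subring generated by $1/N!$, the structure constants, and the nonzero PBW coefficients of $u$ together with their inverses.

As $\Lambda$ is finitely generated, its quotient by a maximal ideal is a finite field. Its characteristic $p$ exceeds $N$. The reduction of $u$ satisfies the assumptions of Proposition \ref{root} and has the same degrees as $u$. These degrees are divisible by $p$ and smaller than $p$, so they are all $0$.
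\end{proof}

\subsection{Linearity of graded isomorphisms}
We return to characteristic $0$.

\begin{theorem}\label{lin}
Let $L$ and $L'$ be admissible graded Lie algebras. Every isomorphism of graded algebras $\psi:U(L')\to U(L)$ preserving the augmentations satisfies $\psi(L')=L$.
\end{theorem}

\begin{proof}
We may assume that $\KK=\Kb$. Set $\fa:=L_0$ and $V:=L_1$, so $L/L_{\geq2}=\fa\ltimes V$. As $\fa$ is abelian, every weight of $V$ is the weight of an eigenvector. Choose eigenvectors $v_1,\dots,v_r$ whose weights form a basis of $\fa^*$, and let $y_1,\dots,y_r$ be the dual basis. We are in the setting of Sect. \ref{3.1}, and the projection $U(L)\to B$ is bijective in degrees $0$ and $1$.

For $v\in L'_1$, the derivation $\ad v$ of $U(L')$ is locally nilpotent. By Corollary \ref{lnd}, the image of $\psi(v)$ in $B$ lies in $S(V)$. It has degree $1$, so $\psi(v)\in V$. Applying the same argument to $\psi^{-1}$ gives $\psi(L'_1)=L_1$, and therefore $\psi(L'_{>0})=L_{>0}$.

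Now let $x\in L'_0$ and $f:=\psi(x)\in S(\fa)$. Then $[f,V]\subseteq V$. Since $[f,v_i]=v_i(\tau_if-f)$, each $\tau_if-f$ is a scalar. In characteristic $0$ this forces the polynomial $f$ to have degree at most $1$. Its constant term is $0$ because $\psi$ preserves the augmentations. Hence $\psi(L'_0)\subseteq L_0$, and equality holds by symmetry.
\end{proof}

\section{From graded to filtered Lie algebras}\label{deform}

Let $L=L_0\oplus\dots\oplus L_c$ be any graded Lie algebra. Denote by $\Gamma$ the group of $\KK[t]$-linear maps $L[t]\to L[t]$ of degree $0$ that are congruent to the identity modulo $t$. Such maps are unipotent, and hence invertible. The group $\Gamma$ acts on graded deformations by $\nu^\theta(x,y):=\theta^{-1}\nu(\theta x,\theta y)$.

\begin{theorem}\label{lift}
Let $\mu$ and $\nu$ be graded deformations of $L$. Assume that there is an isomorphism of graded $\KK[t]$-algebras
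\[
\Phi:U(\nu)/(t^{c+1})\longrightarrow U(\mu)/(t^{c+1})
\]
which reduces to the identity of $U(L)$ modulo $t$. Then $\mu=\nu^\theta$ for some $\theta\in\Gamma$.
\end{theorem}

\begin{proof}
We may replace $(\nu,\Phi)$ by $(\nu^\theta,\Phi\circ U(\theta))$ for any $\theta\in\Gamma$. Suppose that $\nu\equiv\mu\pmod{t^m}$, where $1\leq m\leq c$. We will achieve $\nu\equiv\mu\pmod{t^{m+1}}$ by such replacements. In view of \eqref{mu}, this proves the theorem by induction. All lifts below are taken homogeneous of degree $0$.

Set $R:=U(\mu)/(t^{m+1})$ and $\overline R:=R/(t^m)$. Symmetrization gives a decomposition
\[
R=\big(L[t]/(t^{m+1})\big)\oplus\m,
\]
where $\m$ is the image of the symmetric powers of order different from $1$. Both summands are free over $\KK[t]/(t^{m+1})$ and are stable under $\ad x$ for $x\in L$. We write $\pr$ for the projection to the first summand, and also for its reductions modulo powers of $t$.

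\emph{Step 1.} Modulo $t^m$, the map $\Phi$ is an automorphism of $\overline R$ congruent to the identity modulo $t$. So it equals $\exp\delta$ for a derivation $\delta:\overline R\to t\overline R$. We arrange that $\pr\delta(L)=0$.

By the equivariance of $\pr$, the restriction $\delta_1$ of $\pr\circ\,\delta$ to $L[t]/(t^m)$ is a Lie algebra derivation. Suppose that it is divisible by $t^j$, where $1\leq j<m$. Lift $\exp(-\delta_1)$ to an element $\theta\in\Gamma$. The corresponding replacement does not change $\nu$ modulo $t^m$. By the Baker--Campbell--Hausdorff formula, it changes $\delta$ to
\[
\log\big(\exp(\delta)\exp(-\delta_1)\big)\equiv\delta-\delta_1\pmod{t^{j+1}},
\]
where $\delta_1$ is extended to a derivation of $\overline R$. Thus the new $\delta_1$ is divisible by $t^{j+1}$. After finitely many replacements, $\delta_1=0$.

\emph{Step 2.} Lift $\delta$ to a $\KK[t]$-linear map $D:R\to tR$ with $D(L)\subseteq\m$. Its defect
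\[
O(a,b):=D(ab)-D(a)b-aD(b)
\]
is $\KK[t]$-bilinear with values in $t^mR$. Hence $D\circ O=0$, and $O(a,b)=0$ whenever $a$ or $b$ lies in $tR$. It follows that the Leibniz formula for $D^n(ab)$ holds exactly for all $n\geq2$. So $E:=\exp D$ satisfies $E(ab)-E(a)E(b)=O(a,b)$. In particular, for $x,y\in L$,
\begin{equation}\label{defect}
E([x,y])-[Ex,Ey]=D([x,y])-[Dx,y]-[x,Dy]\in\m,
\end{equation}
where the brackets are commutators in $R$.

\emph{Step 3.} Write $\nu\equiv\mu+t^m\kappa\pmod{t^{m+1}}$ with $\kappa:L\times L\to L$. Since $\Phi$ and $E$ agree modulo $t^m$, there is a linear map $\eta:L\to U(L)$ such that $\Phi(x)=E(x)+t^m\eta(x)$ in $R$ for $x\in L$. Expanding $\Phi(\nu(x,y))=[\Phi x,\Phi y]$ gives
\[
E([x,y])-[Ex,Ey]+t^m\kappa(x,y)=t^m\big([\eta x,y]+[x,\eta y]-\eta([x,y])\big).
\]
Apply $\pr$ and use \eqref{defect}. With $\eta_1:=\pr\circ\,\eta$, we obtain in $L$ that
\[
\kappa(x,y)=[\eta_1x,y]+[x,\eta_1y]-\eta_1([x,y]).
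\]
This says that $\nu^\theta\equiv\mu\pmod{t^{m+1}}$ for $\theta:=1-t^m\eta_1\in\Gamma$.
\end{proof}

\section{Derived equivalences and the proofs of Theorems A and B}\label{der}

\subsection{Derived equivalences and finite dimensional modules}
Let $\g$ be solvable and let $\h$ be arbitrary. Assume that $A:=U(\g)$ and $A':=U(\h)$ are derived equivalent. By Rickard's theorem \cite{R}, there are bounded complexes $P$ of $(A',A)$-bimodules and $P'$ of $(A,A')$-bimodules, perfect on each side, such that
\[
P\Lo_AP'\cong A'\quad\text{and}\quad P'\Lo_{A'}P\cong A
\]
in the derived categories of bimodules. Thus $F:=P\Lo_A-$ and $F':=P'\Lo_{A'}-$ are inverse equivalences, and $\mathbf R\!\Hom_{A^{\mathrm{op}}}(P,P)\cong A'$.

Let $S:=S(\g/[\g,\g])$ and $S':=S(\h/[\h,\h])$ be the largest commutative quotients of $A$ and $A'$. Their spectra $Y$ and $Y'$ are the affine spaces of characters.

\begin{proposition}\label{fd}
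The Lie algebra $\h$ is solvable. After a shift of $P$, the complex $Q:=P\Lo_AS$ is a free right $S$-module of rank $1$ placed in degree $0$. Over $\Kb$, the functor $F$ then restricts to an equivalence of the categories of finite dimensional modules.
\end{proposition}

\begin{proof}
Solvability, projectivity and rank can be checked over $\Kb$, and projective $S$-modules of rank $1$ are free. So we may assume that $\KK=\Kb$. Let $(P_0,d)$ be a bounded complex of finitely generated projective right $A$-modules representing $P$.

\emph{Step 1: $\h$ is solvable.} Let $M$ be a finite dimensional simple $A'$-module. The cohomology of $F'M$ is finite dimensional, so by Lie's theorem $F'M$ is an iterated extension of shifts of the modules $\KK_\lambda$. Hence $M$ is a composition factor of some $H^i(F\KK_\lambda)$. The dimensions of these spaces are bounded by the total number of generators of the terms of $P_0$. On the other hand, a nonsolvable Lie algebra has simple modules of arbitrarily large finite dimension.

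From now on, the roles of $\g$ and $\h$ are symmetric.

\emph{Step 2: each $H^i(Q)$ is a projective $S$-module.} Let $\chi$ be a character of $\g$. The terms of $P_0$ are projective, so there is a $\KK$-linear map $\nabla:P_0\to P_0$ of degree $0$ with
\[
\nabla(xa)=\nabla(x)a+x\,\partial_\chi(a).
\]
Then $d\nabla-\nabla d$ is a cocycle of degree $1$ in $\Hom_{A^{\mathrm{op}}}(P_0,P_0)$. This complex has no cohomology in degree $1$. After subtracting an $A$-linear map from $\nabla$, we may therefore assume that $\nabla$ commutes with $d$.

It follows that the finitely generated $S$-module $H^i(Q)$ carries a connection along every $\partial_\chi$. Its Fitting ideals are thus stable under all partial derivatives, so each of them is $0$ or $S$. This proves the claim. As a consequence,
\begin{equation}\label{base}
H^i(F\KK_\lambda)=H^i(Q)\otimes_S\KK_\lambda,\quad\forall\lambda\in Y.
\end{equation}

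\emph{Step 3: $Q$ has cohomology in only one degree.} Let $m\leq n$ be the lowest and highest degrees in which it has cohomology. The module $H^n(Q)$ is also finitely generated over $A'$, because $S$ is a perfect $A$-module and $A'$ is noetherian. So the support $Z\subseteq Y'\times Y$ of $S'\otimes_{A'}H^n(Q)$ is finite over both factors.

By \eqref{base}, $(\chi,\lambda)\in Z$ if and only if $\KK_\chi$ is a quotient of $H^n(F\KK_\lambda)$. These modules are nonzero for all $\lambda$, so $Z\to Y$ is surjective by Lie's theorem. Hence $\dim Y=\dim Z\leq\dim Y'$. By symmetry equality holds, and so $Z\to Y'$ is surjective as well.

Choose a submodule $\KK_\chi$ of $H^m(F\KK_0)\neq0$, and then $\lambda$ with $(\chi,\lambda)\in Z$. We get
\[
\Ext_A^{m-n}(\KK_\lambda,\KK_0)\cong\Hom_{A'}\big(H^n(F\KK_\lambda),H^m(F\KK_0)\big)\neq0,
\]
which forces $m=n$.

\emph{Step 4.} Shift $P$ so that $m=n=0$. Then $F$ takes finite dimensional modules to finite dimensional modules. By symmetry, $F'$ does the same up to a fixed shift, and this shift is $0$ because $F'F\KK_0\cong\KK_0$. So $F$ restricts to an equivalence of these abelian categories. In particular $F\KK_\lambda$ is simple, hence one dimensional, and $Q$ has rank $1$.
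\end{proof}

\subsection{Recovering the nilradical filtration}
Write $I:=I_\g$ and $I':=I_\h$.

\begin{proposition}\label{tower}
There are algebra isomorphisms $\phi_k:A'/I'^k\to A/I^k$ for $k\geq1$, which preserve the augmentations and commute with the quotient maps.
\end{proposition}

\begin{proof}
Shift $P$ as in Proposition \ref{fd}, so that $F\KK_0$ is a one dimensional module. After twisting the left action on $P$ by a winding automorphism, we may assume that $F\KK_0=\KK_0$.

Consider the perfect complex $Q_k:=P\Lo_A(A/I^k)$ of right $A/I^k$-modules. Since $A/I$ is a quotient of $S$, the complex $Q_1$ is free of rank $1$ in degree $0$. Let $e_1$ be a generator. The ideal $I/I^k$ is nilpotent, so Nakayama's lemma shows that $Q_k$ has no cohomology in positive degrees. Hence the maps $H^0(Q_{k+1})\to H^0(Q_k)$ are surjective, and $e_1$ has compatible lifts $e_k\in H^0(Q_k)$. The cone of $e_k:A/I^k\to Q_k$ has acyclic derived reduction modulo $I$, so it is acyclic. Thus $Q_k$ is a free module with basis $e_k$.

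The formula $a'e_k=e_k\phi_k(a')$ defines compatible homomorphisms $\phi_k:A'\to A/I^k$. On $A/I^k$-modules, $F$ is the restriction of scalars along $\phi_k$. In particular, $\phi_k$ preserves the augmentations. Over $\Kb$, the functor $F$ maps the linkage class of the trivial module of $\g$ onto that of the trivial module of $\h$. By Lemma \ref{link}, $\Ker\phi_1=I'$. Therefore $\phi_k$ factors through $A'/I'^k$.

The same construction for $F'$ gives $\phi'_k:A/I^k\to A'/I'^k$. The functors of restriction along $\phi_k\phi'_k$ and $\phi'_k\phi_k$ are isomorphic to the identity, so both compositions are inner automorphisms. Hence $\phi_k$ is bijective.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{A}]
Only (iv)$\Rightarrow$(i) requires proof. By Proposition \ref{fd}, $\h$ is solvable. The isomorphisms $\phi_k$ of Proposition \ref{tower} are compatible, so they map $I'^j/I'^k$ onto $I^j/I^k$ for $j\leq k$. By Lemma \ref{rees}, they induce a graded isomorphism $\psi:U(\gr\h)\to U(\gr\g)$ preserving the augmentations. By Theorem \ref{lin}, $\psi$ restricts to an isomorphism $\gr\h\to\gr\g$. We use it to identify both with one graded Lie algebra $L=L_0\oplus\dots\oplus L_c$.

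As in Sect. \ref{2.1}, $\g$ and $\h$ define graded deformations $\mu$ and $\nu$ of $L$. By Lemma \ref{rees} again, the $\phi_k$ induce a graded isomorphism $U(\nu)/(t^{c+1})\to U(\mu)/(t^{c+1})$, which is the identity modulo $t$. Theorem \ref{lift} shows that $\mu$ and $\nu$ are conjugate under $\Gamma$. Setting $t=1$, we obtain a Lie algebra isomorphism $\theta:\h\to\g$ with $\gr U(\theta)=\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply the above arguments to $P:=A$, with $A'$ acting through $\phi$, and take $e_k:=1$. Then $\phi_k$ is induced by $\phi$. Hence $\phi(I')=I$ and $\gr\phi=\psi=\gr U(\theta)$.
\end{proof}

\begin{corollary}\label{quot}
Let $\g$ and $\h$ be arbitrary Lie algebras over a field of characteristic $0$. If $U(\g)\cong U(\h)$, then the largest solvable quotients of $\g$ and $\h$ are isomorphic.
\end{corollary}

\begin{proof}
Let $C$ be the ideal of $U(\g)$ generated by all commutators, and let $\mathfrak p$ be the last term of the derived series of $\g$. Since $\mathfrak p=[\mathfrak p,\mathfrak p]$, it lies in every power of $C$. The image of $C$ in $U(\g/\mathfrak p)$ lies in $I_{\g/\mathfrak p}$, whose powers intersect in $0$ by Lemma \ref{rees}. Thus $U(\g/\mathfrak p)=U(\g)/\bigcap_kC^k$ depends only on the algebra $U(\g)$, and Theorem \ref{A} applies.
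\end{proof}

\section{Positive characteristic and nonsolvable Lie algebras}

\subsection{Counterexamples in positive characteristic}
In characteristic $p$, the element $y_i-y_i^p$ is fixed by all of the ozone automorphisms $\tau_j$. The argument of Sect. \ref{frob} avoids such elements by choosing $p$ after the isomorphism. For a fixed $p$, they produce counterexamples. Altering a generator by a $p$-th power is also the mechanism behind the earlier examples in \cite{RU,SU}.

\begin{proof}[Proof of Theorem \ref{C}]
Let $\KK$ have characteristic $p>0$. Consider the following commuting operators on $V:=\KK^3$, written in terms of matrix units:
\[
e:=E_{11}+E_{22},\qquad f:=E_{33},\qquad n:=E_{12}.
\]
Let $\g$ and $\h$ be the semidirect products of the abelian Lie algebras $\KK y_1\oplus\KK y_2$ and $V$, where $(y_1,y_2)$ acts by $(e+n,f)$ and by $(e+n,f+n)$, respectively.

We have $(e+n)^p=e$. So in both enveloping algebras, $w:=y_1-y_1^p$ commutes with $y_1$ and $y_2$ and satisfies $[w,v]=n(v)$ for $v\in V$. Hence there is a homomorphism $U(\h)\to U(\g)$ which fixes $y_1$ and $V$ and sends $y_2$ to $y_2+w$. It has an inverse, given by $y_2\mapsto y_2-w$.

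Both Lie algebras have derived subalgebra $V$. In $\g$, the element $y_2$ acts on $V$ with rank $1$. In $\h$, the element $ay_1+by_2$ acts by $ae+(a+b)n+bf$, which has rank at least $2$ unless $a=b=0$. Therefore $\g\not\cong\h$.
\end{proof}

\subsection{The role of solvability}
We end with an example in characteristic $0$, which shows that our linearity statements fail in the presence of a Levi factor.

\begin{example}\label{takiff}
Let $\g:=(\mathfrak{sl}_2\ltimes W)\oplus\KK z$, where the abelian ideal $W$ is a copy of the adjoint module and $z$ is central. The nilradical is $W\oplus\KK z$, and $\g=\gr\g$. Let $\{x_i\}$ and $\{w_i\}$ be bases of $\mathfrak{sl}_2$ and $W$ that are dual under the Killing form. The element $b:=\sum_ix_iw_i$ is central in $U(\mathfrak{sl}_2\ltimes W)$ and has degree $1$. Hence $z\mapsto z+b$ defines a graded automorphism of $U(\g)$ which fixes $\mathfrak{sl}_2\ltimes W$ and preserves the augmentation, but does not preserve $\g$. So the conclusions of Theorems \ref{lin} and \ref{B} do not hold for $\g$.
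\end{example}

\end{document}
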